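# Strong unique continuation at an anisotropic interface: a sharp dichotomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a real elliptic operator div(A∇·) whose matrix is Lipschitz on each side of an interface and jumps across it. Whether strong unique continuation holds at points of the interface has been an open problem, solved so far in dimension two and for scalar coefficients. We settle the general case. Strong unique continuation holds at a point if the two metrics induced on the interface are conformal at that point. If they are not, it fails for some piecewise smooth coefficients with the same one-sided values. We also determine, up to an absolute factor, the critical exponent γ for which decay like exp(−r^{−γ}) forces a solution to vanish.

## 1. The problem and the results

Let $\Sigma\subset\mathbb R^n$, $n\ge2$, be a $C^{1,1}$ hypersurface that divides a neighbourhood $\Omega$ of a point $X_0\in\Sigma$ into two sides $\Omega_\pm$. Let $A=A_\pm$ on $\Omega_\pm$, where $A_\pm$ are real, symmetric, uniformly positive definite and Lipschitz. Put $L=\operatorname{div}(A\nabla\,\cdot)$. A *solution* is a function $u\in H^1(\Omega)$ such that, for some constant $M$,

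$$Lu\in L^2(\Omega),\qquad |Lu|\le M(|u|+|\nabla u|).\tag{1.1}$$

Here $Lu$ is a distribution on all of $\Omega$, so the usual transmission conditions are included. We call $u$ *nontrivial* if it does not vanish identically in any neighbourhood of $X_0$, and we write

$$H(r)=\|u\|_{L^2(B_r(X_0))}.$$

The *strong unique continuation property* (SUCP) at $X_0$ says that no nontrivial solution satisfies $H(r)=O(r^N)$ for every $N$.

### Previous results

Without a jump, SUCP is classical [3, 11]. In the plane, it holds for $Lu=0$ even with bounded measurable coefficients, by quasiconformal methods (see [1]).

Carleman estimates across an interface are due to Le Rousseau and Robbiano [14] for scalar coefficients, and to Le Rousseau and Lerner [13] for piecewise smooth matrices. Di Cristo, Francini, Lin, Vessella and Wang [7] proved them for piecewise Lipschitz matrices. Complex coefficients are treated in [4, 9]. These estimates give unique continuation from open sets and Hölder propagation of smallness [5, 8], but not SUCP.

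SUCP at an interface point is listed as an open problem in Lerner's book [12, §10.4.3]; see also the introduction of [6]. The best result I know is that of Dai, Francini and Vessella [6]. They prove a doubling inequality and SUCP for $\operatorname{div}(a\nabla u)=0$ with **scalar** piecewise Lipschitz $a$, and leave the matrix case open.

### New results

On the tangent space $T_{X_0}\Sigma$ consider the quadratic forms $g_\pm(v)=A_\pm(X_0)^{-1}v\cdot v$. Define

$$K=\left(\frac{\max_{v\ne0}\,g_+(v)/g_-(v)}{\min_{v\ne0}\,g_+(v)/g_-(v)}\right)^{1/2}\ge1 .$$

Thus $K=1$ exactly when $g_+$ and $g_-$ are proportional. This is automatic when $n=2$.

**Theorem A.** *Suppose $K=1$. For every nontrivial solution there is a constant $C_u$ such that $H(2r)\le C_uH(r)$ for all small $r$. In particular, SUCP holds at $X_0$.*

No conformality is assumed at other points of $\Sigma$.

For $K>1$, let $\gamma_-(K)$ be the supremum of those $\gamma\in(0,1)$ for which

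$$\big(\sqrt K\,|\cos\theta|\big)^{\gamma}\cos(\gamma\theta)>1\quad\text{for some }\theta\in(\pi/2,\pi).\tag{1.2}$$

This number is positive; see (1.3).

**Theorem B.** *Let $\Sigma$ be a hyperplane through $X_0=0$, and let $A^0_\pm$ be any constant positive definite matrices with $K>1$. Let $0<\gamma<\gamma_-(K)$. On some ball centred at $0$ there are a real symmetric positive definite matrix $A$ and a real Lipschitz function $u$, both $C^\infty$ up to $\Sigma$ from each side, such that:*

1. *$A_\pm-A_\pm^0$ vanishes to infinite order at $0$;*
2. *$\operatorname{div}(A\nabla u)=0$ in the whole ball;*
3. *$u$ is nontrivial and $|u(X)|\le\exp(-|X|^{-\gamma})$.*

For example, one may take $\Sigma=\{X_3=0\}\subset\mathbb R^3$, $A^0_+=I$ and $A_-^0=\operatorname{diag}(1+\epsilon,1,1)$, with any $\epsilon>0$.

**Theorem C.** *Let $K\ge 1$ and $\gamma>\min\{1,2(K-1)\}$. Every nontrivial solution satisfies $H(r)\ge\exp(-r^{-\gamma})$ for all small $r$.*

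Now fix $\Sigma$, $X_0$ and the two matrices $A_\pm(X_0)$. Let $\gamma_*$ be the infimum of the $\gamma>0$ such that no operator with these data has a nontrivial solution with $H(r)=O(\exp(-r^{-\gamma}))$.

**Corollary D.** *SUCP at $X_0$ holds for all operators with the given data if and only if $K=1$. Moreover,*

$$\tfrac1{30}\min\{1,K-1\}\le\gamma_-(K)\le\gamma_*\le\min\{1,2(K-1)\},\tag{1.3}$$

*where $\gamma_-(1)=0$. As $K\to\infty$, $\gamma_-(K)\to1$.*

So the threshold in Theorem C has the right order for every $K$, and the universal exponent $1$ cannot be lowered. We do not determine the exact value of $\gamma_*$ for $K>1$.

### Method

The positive results use the key idea of [7]. One gives the Carleman weight a kink at the interface and treats the frozen problem by tangential Fourier transform and factorization, as in [13]. One then reaches Lipschitz coefficients and curved weights by localizing at scale $\tau^{-1/2}$, a device that [7] adapts from Trèves.

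In [7] the weight increases across the interface and has a small tangential gradient. A singular radial weight has its gradient *tangent* to the interface. We show that the method still works if one adds an arbitrarily small V-shaped kink, whatever the anisotropy.

The counterexample is built from the complex null covectors that appear in the same factorization. It is a sum of two functions of the type $\exp(-\zeta^{-\gamma})$, each of which dominates near the branch cut of the other. It is related in spirit to Alinhac's counterexamples [2] for operators with non-conjugate complex characteristics, although our operator is real and of second order.

We use three standard facts: Caccioppoli's inequality, interior $H^2$ regularity for Lipschitz coefficients, and the following consequence of [3, 11].

**(UC)** If $A$ is Lipschitz on a connected open set, a solution of (1.1) there that vanishes on a nonempty open subset vanishes identically.

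## 2. Normal form

A bi-Lipschitz change of variables $T$ replaces $A$ by $DT\,A\,DT^t/|\det DT|$ and preserves the class (1.1). After flattening $\Sigma$, we may write $X=(x,y)\in\mathbb R^{n-1}\times\mathbb R$, with $\Sigma=\{y=0\}$ and $X_0=0$.

We next use maps that are linear on each half-space and continuous across $\Sigma$. They preserve $K$ and the one-sided regularity of $A$. The shear

$$(x,y)\mapsto(x-t_\pm y,\,y),\qquad t_\pm=\big(a^\pm_{jn}(0)/a^\pm_{nn}(0)\big)_{j<n},\tag{2.1}$$

makes $A_\pm(0)$ block diagonal. A linear change of $x$ makes the two tangential blocks diagonal and inverse to each other, up to scalar factors. Dilating $y$ separately on the two sides, we arrive at

$$A^0_\pm:=A_\pm(0)=a_\pm\operatorname{diag}(D^{\pm1},1),\qquad a_\pm>0,\tag{2.2}$$

where $D$ is diagonal with largest entry $\sqrt K$ and smallest entry $1/\sqrt K$.

These changes distort distances by bounded factors. This does not affect doubling. It does not affect Theorems B and C either, since their conditions on $\gamma$ are strict. We assume (2.2) from now on.

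Norms are $L^2$ norms, and a set in a subscript is the domain of integration. We use the pointwise notation

$$[u]_\tau=\tau|u|+|\nabla u|.$$

## 3. A Carleman estimate for V-shaped weights

Let $\phi$ be continuous on $\mathbb R^n\setminus\{0\}$. Suppose that its restrictions $\phi_\pm$ to $\{\pm y\ge0\}\setminus\{0\}$ are smooth and have nonvanishing gradient. We call $\phi$ *admissible* if the following two conditions hold.

**(V)** $\pm\partial_y\phi_\pm>0$ on $\{y=0\}\setminus\{0\}$.

**(P)** At every point of $\{\pm y\ge0\}\setminus\{0\}$,
$$\phi_\pm''(e,e)+\phi_\pm''(e',e')>0$$
whenever $e,e'$ are orthonormal for the scalar product given by $(A^0_\pm)^{-1}$ and $e$ is parallel to $A_\pm^0\nabla\phi_\pm$.

Condition (P) is Hörmander's pseudoconvexity condition [10]. Put

$$U=\{1/2<|X|<4\},\qquad U'=\{1<|X|<2\}.$$

We say that $A$ is *$\eta$-close* to $A^0$ if, on each half of $U$, the supremum norm and the Lipschitz constant of $A_\pm-A^0_\pm$ are at most $\eta$.

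**Proposition 3.1.** *Let $\phi$ be admissible. There are $\eta,C,\tau_0>0$ such that, if $A$ is $\eta$-close to $A^0$, $\tau\ge\tau_0$, $u\in H^1(U)$ and $Lu\in L^2(U)$, then*

$$\tau^{1/2}\|e^{\tau\phi}[u]_\tau\|_{U'}\le C\big(\|e^{\tau\phi}Lu\|_U+\|e^{\tau\phi}[u]_\tau\|_U\big).$$

We need two lemmas. The first controls a thin layer around the interface for the frozen problem.

**Lemma 3.2.** *Given $\alpha,P>0$, there is $\eta>0$ with the following property. Let $A_\pm$ be constant with $|A_\pm-A_\pm^0|\le\eta$, and let $p\in\mathbb R^{n-1}$, $|p|\le P$. Suppose that $w\in H^1(\mathbb R^n)$ and $f,F\in L^2$ have compact support and*
$$\operatorname{div}(A\nabla w)=f+\operatorname{div}F.$$
*Then, for all $\tau>0$ and $T\ge1$,*

$$\tau\|e^{\tau p\cdot x}[w]_\tau\|_{\{|y|<T/\tau\}}\le C_T\big\|e^{\tau(p\cdot x+\alpha|y|)}(|f|+\tau|F|)\big\|,$$

*where $C_T$ depends only on $T,\alpha,P,A^0$.*

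*Proof.* By scaling, take $\tau=1$. For small $\eta$, the shear (2.1) changes $p\cdot x$ by at most $\alpha|y|/2$. It therefore suffices to prove the estimate with $\beta=\alpha/2$ in place of $\alpha$, for matrices $A_\pm=a_\pm\operatorname{diag}(B_\pm,1)$ in a compact set of positive definite matrices.

Let $W,\tilde f,\tilde F$ be the Fourier transforms in $x$ of $e^{p\cdot x}w$, $e^{p\cdot x}f$, $e^{p\cdot x}F$. Fix the frequency $\xi$ and put

$$\zeta=\xi+ip,\qquad \mu_\pm^2=B_\pm\zeta\cdot\zeta,\qquad\operatorname{Re}\mu_\pm\ge0,$$

where the dot product is bilinear. Write $a=a_\pm$ and $\mu=\mu_\pm$ on $\pm y>0$. Then

$$(aW')'-a\mu^2W=g+G'\quad\text{in }\mathcal D'(\mathbb R),$$

with $g=\tilde f+i\sum_{j<n}\zeta_j\tilde F_j$ and $G=\tilde F_n$. Set

$$\Lambda=1+|\xi|,\qquad \mathcal N=\Lambda^{-1}\|e^{\beta|y|}g\|+\|e^{\beta|y|}G\|.$$

By Plancherel's theorem it is enough to show that

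$$\Lambda\|W\|_{(-T,T)}+\|W'\|_{(-T,T)}\le C_T\mathcal N.\tag{3.1}$$

If $|\xi|$ exceeds a fixed constant, then $\operatorname{Re}\mu_\pm^2\ge c\Lambda^2$. Testing the equation with $\overline W$ and taking real parts gives (3.1).

For the remaining $\xi$, both $\Lambda$ and $\mu_\pm$ are bounded. The functions $W$ and $V=aW'-G$ belong to $H^1(\mathbb R)$, have compact support, and satisfy

$$aW'=V+G,\qquad V'=a\mu^2W+g.\tag{3.2}$$

On either half-line, if $\nu^2=\mu^2$, then

$$\big(e^{-\nu y}(V+a\nu W)\big)'=e^{-\nu y}(g+\nu G).$$

Integrate over $y>0$ with $\nu=\mu_+$, and over $y<0$ with $\nu=-\mu_-$. In both cases $|e^{-\nu y}|\le1$, so

$$|V(0)+a_+\mu_+W(0)|+|V(0)-a_-\mu_-W(0)|\le C\mathcal N.\tag{3.3}$$

If $\operatorname{Re}\mu_+\ge\beta/2$, then $|a_+\mu_++a_-\mu_-|\ge a_+\beta/2$. Hence (3.3) gives $|W(0)|\le C\mathcal N$.

If $\operatorname{Re}\mu_+<\beta/2$, let $s(y)=\sinh(\mu_+y)/\mu_+$, with $s(y)=y$ when $\mu_+=0$. By (3.2), $(sV-a_+s'W)'=sg-s'G$ on $y>0$. Therefore

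$$a_+W(0)=\int_0^\infty(sg-s'G)\,dy .$$

Since $|s|+|s'|\le(1+y)e^{\beta y/2}$, we again get $|W(0)|\le C\mathcal N$.

In both cases (3.3) now gives $|V(0)|\le C\mathcal N$. Gronwall's inequality for (3.2) on $[-T,T]$ proves (3.1). ∎

The second lemma is the classical interior estimate. We include its proof to show that the constants are uniform.

**Lemma 3.3.** *Let $\phi$ be admissible. There are $\eta,C,\tau_0>0$ such that*
$$\tau^{1/2}\|e^{\tau\phi}[w]_\tau\|\le C\|e^{\tau\phi}Lw\|$$
*whenever $A$ is $\eta$-close to $A^0$, $\tau\ge\tau_0$, and $w\in H^2$ has compact support in $U\setminus\{y=0\}$.*

*Proof.* Treat each side separately, in linear coordinates in which $A^0=I$. We may assume that $w$ is real and smooth. Let $e=\nabla\phi/|\nabla\phi|$. By (P) and compactness, there is $c_1>0$ such that, with $\lambda=\phi''(e,e)-c_1$, the form $\phi''+\lambda I$ is uniformly positive on $e^\perp$. Hence

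$$\phi''(\xi,\xi)+\lambda|\xi|^2\ge c|\xi|^2-C(\nabla\phi\cdot\xi)^2\qquad(\xi\in\mathbb R^n).\tag{3.4}$$

Put $v=e^{\tau\phi}w$, $Y=A\nabla\phi$, $q=Y\cdot\nabla\phi$ and $m=\frac12\Delta\phi+\lambda$. Define

$$Sv=Lv+\tau^2qv,\qquad Nv=Y\cdot\nabla v+mv .$$

Then $e^{\tau\phi}Lw=Sv-2\tau Nv+O(\tau)v$. Integration by parts, with summation over repeated indices, gives

$$
\begin{aligned}
-\int Sv\,Nv=\int\Big(&a_{ij}(\partial_jY_k)\partial_iv\,\partial_kv-\tfrac12\partial_k(Y_ka_{ij})\partial_iv\,\partial_jv+mA\nabla v\cdot\nabla v\\
&+vA\nabla v\cdot\nabla m+\tau^2\big(\tfrac12\operatorname{div}(qY)-mq\big)v^2\Big).
\end{aligned}
$$

At most one derivative falls on $A$. So the right side equals

$$\int\Big(\phi''(\nabla v,\nabla v)+\lambda|\nabla v|^2+c_1\tau^2|\nabla\phi|^2v^2\Big)+O(\eta+\tau^{-1})\|[v]_\tau\|^2 .$$

Also $|\nabla\phi\cdot\nabla v|\le|Nv|+C|v|+C\eta|\nabla v|$. For small $\eta$ and large $\tau$, (3.4) therefore gives

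$$-\int Sv\,Nv\ge c\|[v]_\tau\|^2-C\|Nv\|^2 .$$

Consequently, for large $\tau$,

$$\|Sv-2\tau Nv\|^2\ge4\tau^2\|Nv\|^2-4\tau\int Sv\,Nv\ge c\tau\|[v]_\tau\|^2 .$$

The term $O(\tau)v$ can be absorbed, and $[v]_\tau$ is comparable to $e^{\tau\phi}[w]_\tau$. ∎

*Proof of Proposition 3.1.* Fix $\chi\in C_c^\infty(U)$ with $0\le\chi\le1$ and $\chi=1$ on $U'$. Write

$$\mathcal E=e^{\tau\phi}[u]_\tau,\qquad \mathcal R=\|e^{\tau\phi}Lu\|_U+\|\mathcal E\|_U .$$

Choose $\alpha,P>0$ with $\pm\partial_y\phi_\pm\ge2\alpha$ and $|\nabla_x\phi|\le P$ on $\overline U\cap\{y=0\}$. Take $\eta$ small enough for both lemmas.

**Step 1: localization at scale $\tau^{-1/2}$.** We claim that, for each $T\ge1$ and all sufficiently large $\tau$,

$$\tau\|\chi\mathcal E\|_{\{|y|<T/\tau\}}\le C_T\big(\mathcal R+\tau^{1/2}\|e^{-\alpha\tau|y|}\chi\mathcal E\|\big).\tag{3.5}$$

Let $h=\tau^{-1/2}$. For $k\in\mathbb Z^{n-1}$ put

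$$X_k=(hk,0),\qquad Q_k=X_k+h[-1,1]^n,\qquad Q_k^*=X_k+h[-2,2]^n .$$

Keep only those $k$ for which $Q_k$ meets $\operatorname{supp}\chi$. For large $\tau$, the cubes $Q_k^*$ lie in $U$, and the cubes $Q_k$ cover $\operatorname{supp}\chi\cap\{|y|<T/\tau\}$. Choose smooth $0\le\vartheta_k\le1$, supported in $Q_k^*$ and equal to $1$ on $Q_k$, with $|\nabla\vartheta_k|\le C/h$.

Let $A^k$ equal $A_\pm(X_k)$ on $\pm y>0$. Then $\operatorname{div}(A^k\nabla(\vartheta_ku))=f+\operatorname{div}F$, where

$$f=\vartheta_kLu+A\nabla u\cdot\nabla\vartheta_k,\qquad F=\vartheta_k(A^k-A)\nabla u+uA^k\nabla\vartheta_k .\tag{3.6}$$

Since $|A^k-A|\le Ch$ on $Q_k^*$,

$$|f|+\tau|F|\le|Lu|+C\tau^{1/2}[u]_\tau .$$

Let $\ell_k(x)=\phi(X_k)+\nabla_x\phi(X_k)\cdot(x-hk)$. Taylor's formula on each side, together with $\tau h^2=1$, shows that on $Q_k^*$

$$\tau(\ell_k+\alpha|y|)\le\tau(\phi-\alpha|y|)+C .$$

It also shows that $\tau\phi\le\tau\ell_k+CT$ on $Q_k^*\cap\{|y|<T/\tau\}$. Lemma 3.2, applied to $\vartheta_ku$, therefore gives

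$$\tau\|\mathcal E\|_{Q_k\cap\{|y|<T/\tau\}}\le C_T\big(\|e^{\tau\phi}Lu\|_{Q_k^*}+\tau^{1/2}\|e^{-\alpha\tau|y|}\mathcal E\|_{Q_k^*}\big).$$

Multiply by $\max_{Q_k^*}\chi$, which is at most $\min\{1,\chi+Ch\}$ at every point of $Q_k^*$. Then square and sum over $k$. The cubes have bounded overlap and $h\tau^{1/2}=1$, so (3.5) follows.

**Step 2: the rest of the annulus.** Let $0\le\rho\le1$ be smooth, equal to $0$ on $[-\frac12,\frac12]$ and to $1$ outside $(-1,1)$. The function $w=\rho(\tau y)\chi u$ belongs to $H^2$ by interior regularity, and

$$|Lw|\le|Lu|+C[u]_\tau+C\tau\chi[u]_\tau\mathbf 1_{\{|y|<1/\tau\}} .$$

On $|y|\ge1/\tau$ we have $\chi[u]_\tau\le[w]_\tau+C|u|$. Lemma 3.3, followed by (3.5) with $T=1$, gives

$$
\begin{aligned}
\tau^{1/2}\|\chi\mathcal E\|&\le C\mathcal R+C\tau\|\chi\mathcal E\|_{\{|y|<1/\tau\}}\\
&\le C_*\big(\mathcal R+\tau^{1/2}\|e^{-\alpha\tau|y|}\chi\mathcal E\|\big).
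\end{aligned}
$$

**Step 3: absorption.** Split the last norm at $|y|=T/\tau$ and use (3.5) again:

$$\tau^{1/2}\|e^{-\alpha\tau|y|}\chi\mathcal E\|\le e^{-\alpha T}\tau^{1/2}\|\chi\mathcal E\|+C_T\big(\mathcal R+\|\chi\mathcal E\|\big).$$

The constant $C_*$ does not depend on $T$. Fix $T$ with $C_*e^{-\alpha T}\le\frac12$. Since $\|\chi\mathcal E\|\le\mathcal R$, we obtain $\tau^{1/2}\|\chi\mathcal E\|\le C\mathcal R$. ∎

## 4. Proof of Theorem C

**Lemma 4.1.** *Suppose that $\gamma>2(K-1)$ or $1<\gamma<2$. There is an admissible weight that is homogeneous of degree $-\gamma$ and positive on $\{y\ne0\}$.*

*Proof.* By homogeneity it suffices to check the conditions on $|X|=1$.

*Case $\gamma>2(K-1)$.* Take
$$\phi=|X|^{-\gamma}\big(1+\epsilon|y|/|X|\big).$$
Condition (V) holds for every $\epsilon>0$. When $\epsilon=0$,

$$\phi''(v,v)=\gamma\big((\gamma+2)(X\cdot v)^2-|v|^2\big).$$

By (2.2), the extreme eigenvalues of $A^0_\pm$ are $\lambda$ and $K\lambda$, where $\lambda=a_\pm/\sqrt K$. For $e,e'$ as in (P), we have $(X\cdot e)^2=A_\pm^0X\cdot X\ge\lambda$ and $|e|^2,|e'|^2\le K\lambda$. The sum in (P) is thus at least $\gamma\lambda(\gamma+2-2K)>0$. By compactness, (P) and the nonvanishing of the gradient persist for small $\epsilon>0$.

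*Case $1<\gamma<2$.* We construct a weight that vanishes on $\{y=0\}$. The two sides can then be treated separately. In the coordinates $(D^{\mp1/2}x,|y|)$, the matrix is scalar and the half-space is $\{y\ge0\}$. Adapting a weight of Li and Šverák [15], put

$$\ell=y+\epsilon|X|,\qquad\psi=\ell^\gamma-\epsilon^\gamma|X|^\gamma .$$

On the unit half-sphere, $\epsilon\le\ell\le2$ and

$$\nabla\psi=\gamma\ell^{\gamma-1}\big(e_n+O(\epsilon)\big),\qquad\nabla\ell=e_n+O(\epsilon).$$

Since $\ell$ is convex and $\gamma<2$,

$$\psi''(v,v)\ge\gamma(\gamma-1)\ell^{\gamma-2}(\nabla\ell\cdot v)^2-\gamma\epsilon^\gamma|v|^2 .$$

As $\ell^{\gamma-2}\ge\frac12$, the function $\psi$ satisfies (P) and $\partial_y\psi>0$ when $\epsilon$ is small. It vanishes on $y=0$ and is positive for $y>0$.

Condition (P) is conformally invariant. Indeed, the Hessian of $\psi$ in the metric $e^{2\omega}|dX|^2$ is

$$\psi''-d\omega\otimes d\psi-d\psi\otimes d\omega+(\nabla\omega\cdot\nabla\psi)I,$$

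and the sum of the last three terms has zero trace on every two-plane containing $\nabla\psi$. Inversion is conformal, so

$$\phi(X)=\psi(X/|X|^2)=|X|^{-2\gamma}\psi(X)$$

has all the required properties. ∎

*Proof of Theorem C.* By Lemma 4.1 there is such a weight $\phi$ of degree $-\gamma'$, for some $0<\gamma'<\gamma$. Put $r_j=2^{-j}$, $S_j=\{r_j<|X|<2r_j\}$, and

$$I_j=\int_{S_j}e^{2\tau\phi}\big(\tau^2r_j^{-2\gamma'}|u|^2+r_j^2|\nabla u|^2\big).$$

Fix $j_0$ so large that $A(r_j\,\cdot)$ is $\eta$-close to $A^0$ for all $j\ge j_0$. Apply Proposition 3.1 to $u(r_j\,\cdot)$ with parameter $\tau r_j^{-\gamma'}$. By (1.1), the first term on its right side is bounded by a constant times the second. Hence

$$\tau I_j\le C(I_{j-1}+I_j+I_{j+1})\qquad(j>j_0,\ \tau\ge\tau_0),$$

with $C$ independent of $j$ and $\tau$. For all large $\tau$, it follows that $2I_j\le I_{j-1}+I_{j+1}$. That is, the sequence $(I_j)_{j\ge j_0}$ is convex.

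Let $m=\sup_{S_{j_0}}\phi$. The open set

$$O=\{0<|X|<r_{j_0}:\ \phi(X)>m+1\}$$

meets both open half-balls. If $u$ vanished on $O$, then (UC), applied on each side, would give $u=0$ near $0$. So there is $j_1>j_0$ with $\|u\|_{O\cap S_{j_1}}>0$. With constants depending on $u$ but not on $\tau$,

$$I_{j_1}\ge ce^{2\tau(m+1)},\qquad I_{j_0}\le C\tau^2e^{2\tau m}.$$

Fix a large $\tau$ for which $I_{j_1}>I_{j_0}$. Convexity gives $I_j\ge I_{j_1}>0$ for all $j\ge j_1$. On the other hand, Caccioppoli's inequality gives

$$I_j\le C\exp(Cr_j^{-\gamma'})H(4r_j)^2 .$$

Thus $H(r)\ge c\exp(-Cr^{-\gamma'})$ for small $r$. Since $\gamma'<\gamma$, the theorem follows. ∎

## 5. Proof of Theorem A

When $K=1$, the normal form is $A^0=aI$, with $a=a_\pm$ on $\pm y>0$. Moreover $|A-aI|\le C|X|$. We show that a failure of doubling would force decay like $e^{-c/r}$, which Theorem C excludes. The scheme of first upgrading flatness to exponential decay is familiar for continuous coefficients; see Regbaoui [16].

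**Lemma 5.1.** *Let $\tau\in\{\frac32,\frac52,\dots\}$ and $\sigma=\tau+n/2$. Suppose that $w\in H^1$ and $f,F\in L^2$ have compact support in $\mathbb R^n\setminus\{0\}$, and that $\operatorname{div}(a\nabla w)=f+\operatorname{div}F$. Then*

$$\big\||X|^{-\sigma}(\tau|w|+|X||\nabla w|)\big\|\le C\big\||X|^{-\sigma}(|X|^2|f|+\tau|X||F|)\big\|,\tag{5.1}$$

*with $C$ independent of $\tau$.*

*Proof.* Consider the self-adjoint operator on $L^2(S^{n-1},a\,d\omega)$ associated with the form $\int a|\nabla_\omega v|^2$.

Let $Y$ be a homogeneous harmonic polynomial of degree $k$. If $Y$ is even in $y$, it is a weak solution of $\operatorname{div}(a\nabla\,\cdot)=0$. If $Y$ is odd in $y$, then $Y/a$ is a weak solution. The restrictions of these functions to the sphere are eigenfunctions with eigenvalue $k(k+n-2)$. They span a dense subspace, because every $L^2$ function has the form $v_{\rm even}+v_{\rm odd}/a$. So there is an orthonormal eigenbasis with these eigenvalues.

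Write $X=e^t\omega$ and $w=e^{\tau t}v$, and test the equation with $e^{-(\tau+n-2)t}\overline\psi$. Let $\mathcal R$ be the norm on the right of (5.1). On the cylinder, let $\|\psi\|_{1,\tau}=\tau\|\psi\|+\|\nabla_{t,\omega}\psi\|$. We get

$$\left|\iint a\Big((v_t+\tau v)\big(\overline\psi_t-(\tau+n-2)\overline\psi\big)+\nabla_\omega v\cdot\nabla_\omega\overline\psi\Big)dt\,d\omega\right|\le\frac C\tau\,\mathcal R\,\|\psi\|_{1,\tau}.$$

By density this holds for all $\psi\in H^1(\mathbb R\times S^{n-1})$.

Expand in the eigenbasis and take the Fourier transform in $t$, with dual variable $s$. The norm $\|\cdot\|_{1,\tau}$ is uniformly equivalent to the norm with multiplier $k+\tau+|s|$. The form on the left is diagonal, with multiplier

$$(k-\tau-is)(k+\tau+n-2+is).$$

Since $|k-\tau-is|\ge\frac12$, we have

$$k+\tau+|s|\le2\tau+2|k-\tau-is|\le(4\tau+2)|k-\tau-is| .$$

The multiplier of the form therefore has modulus at least $c\tau^{-1}(k+\tau+|s|)^2$. Taking the supremum over $\psi$ gives $\|v\|_{1,\tau}\le C\mathcal R$, which implies (5.1). ∎

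*Proof of Theorem A.* Let $\tau$ be a large half-integer and put $R=c_0/\tau$, where $c_0>0$ is chosen below. Let $0<r\le R/2$. Choose a smooth $0\le\chi\le1$, equal to $1$ on $\{r/2\le|X|\le R\}$ and supported in $\{r/4\le|X|\le2R\}$, with $|X||\nabla\chi|\le C$.

As in (3.6), $\operatorname{div}(a\nabla(\chi u))=f+\operatorname{div}F$, where

$$f=\chi Lu+A\nabla u\cdot\nabla\chi,\qquad F=\chi(aI-A)\nabla u+au\nabla\chi .$$

With $J=\tau|u|+|X||\nabla u|$, we have

$$|X|^2|f|+\tau|X||F|\le C\tau|X|\chi J+C|X||\nabla\chi|J .$$

On the support of $\chi$, $\tau|X|\le2c_0$. Fix $c_0$, independently of $\tau$, so small that the first term is absorbed in (5.1). Caccioppoli's inequality then gives

$$\||X|^{-\sigma}\chi J\|\le C\big\||X|^{1-\sigma}|\nabla\chi|J\big\|\le C\tau\big((4/r)^\sigma H(r)+R^{-\sigma}H(4R)\big).$$

For $r\le\rho\le R$, the left side is at least $\tau\rho^{-\sigma}(H(\rho)-H(r/2))$. Therefore

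$$\rho^{-\sigma}H(\rho)\le C_1\big((4/r)^\sigma H(r)+R^{-\sigma}H(4R)\big),\tag{5.2}$$

with $C_1$ independent of $\tau,r,\rho$.

Theorem C with $\gamma=\frac12$ shows that

$$2^\sigma H(R/2)\ge2^\sigma\exp\big(-(2\tau/c_0)^{1/2}\big)\longrightarrow\infty\qquad(\tau\to\infty).$$

We can thus fix $\tau$ such that $2^\sigma H(R/2)\ge2C_1H(4R)$. Taking $\rho=R/2$ in (5.2) yields

$$R^{-\sigma}H(4R)\le(4/r)^\sigma H(r)\qquad(0<r\le R/2).$$

In particular $H(r)\ge c\,r^\sigma$, which is SUCP. Inserting the last display into (5.2) with $\rho=2r$ gives $H(2r)\le2C_18^\sigma H(r)$. ∎

## 6. Proof of Theorem B

Let $b=\sqrt K>1$, and order the coordinates so that the first two entries of $D$ are $b$ and $1/b$. It suffices to treat $n=3$. In higher dimensions we use the same functions, independent of the extra variables, and leave the other matrix entries unchanged. Thus $X=(x_1,x_2,y)$ and

$$A_+^0=a_+\operatorname{diag}(b,b^{-1},1),\qquad A_-^0=a_-\operatorname{diag}(b^{-1},b,1).$$

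Write $L^0=\operatorname{div}(A^0\nabla\,\cdot)$. In this section, "piecewise smooth" means $C^\infty$ up to $\{y=0\}$ from each side. Pointwise bounds on derivatives are understood on each side, near $0$.

Let $\gamma,\theta$ satisfy (1.2). We construct an example with $|u|\le C\exp(-c|X|^{-\gamma})$. This proves the theorem for every smaller exponent, and hence for every exponent below $\gamma_-(K)$.

### Step 1. Two approximate solutions

Put $q=b|\cos\theta|$. By (1.2), $q>1$ and $\gamma\theta<\pi/2$. Choose $\theta'\in(\theta,\pi)$ and $m,\delta>0$ such that

$$m<\cos(\gamma\theta'),\qquad mq^\gamma=1+\delta .$$

Take a real $\chi\in C_c^\infty((-\theta',\theta'))$ equal to $1$ on $[-\theta,\theta]$. Using the principal branch, define

$$\Phi(\zeta)=\exp(-\zeta^{-\gamma}),\qquad\Psi(\zeta)=\chi(\arg\zeta)\operatorname{Re}\Phi(\zeta),$$

and set $\Psi=0$ on $(-\infty,0]$. We have

$$|\Phi(\zeta)|=\exp\big(-|\zeta|^{-\gamma}\cos(\gamma\arg\zeta)\big).$$

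Hence $\Psi\in C^\infty(\mathbb C)$, and on bounded sets

$$|\partial^\alpha\Psi(\zeta)|\le C_\alpha\exp(-m|\zeta|^{-\gamma})\quad\text{for every }\alpha .\tag{6.1}$$

Let $\dot\Psi$ be the derivative of $\Psi$ with respect to $\operatorname{Re}\zeta$. Both $\Psi$ and $\dot\Psi$ are harmonic outside the closed set

$$S=\{0\}\cup\{\theta\le|\arg\zeta|\le\theta'\}.$$

Put $y_\pm=\max(\pm y,0)$ and $\kappa=(b^3-b^{-1})^{1/2}$. Define

$$Z_1=x_1+\kappa y_-+ibx_2,\qquad Z_2=x_2+\kappa y_++ibx_1,$$

$$u_1=\Psi(Z_1)-\kappa\frac{a_-}{a_+}\,y_+\dot\Psi(Z_1),\qquad u_2=\Psi(Z_2)-\kappa\frac{a_+}{a_-}\,y_-\dot\Psi(Z_2).$$

**The solution will be $u=u_1+u_2$.** It is real and piecewise smooth. By (6.1), $|u|\le C\exp(-c|X|^{-\gamma})$.

The substitution $(x_1,x_2,y,a_+,a_-)\mapsto(x_2,x_1,-y,a_-,a_+)$ exchanges the indices $1$ and $2$. So each statement below has a symmetric counterpart.

The function $u_1$ is continuous across $y=0$, and both one-sided values of $a_\pm\partial_yu_1$ there equal $-\kappa a_-\dot\Psi(Z_1)$. Thus the distribution

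$$f_1:=L^0u_1$$

has no surface term and is a piecewise smooth function. We claim that it vanishes outside the closed cone

$$\Gamma_1=\{X:Z_1(X)\in S\}.$$

For $y<0$, the covector $\nabla Z_1=(1,ib,-\kappa)$ is null for $A_-^0$, because $b^{-1}-b^3+\kappa^2=0$. For $y>0$, the covector $\nabla Z_1=(1,ib,0)$ is null for $A_+^0$. So, on each side, $L^0$ annihilates harmonic functions of $Z_1$. For $y>0$ it also annihilates their products with $y$, since $Z_1$ is independent of $y$ there and $A_+^0$ is diagonal. This proves the claim.

Likewise, $f_2=L^0u_2$ is supported in $\Gamma_2=\{Z_2\in S\}$.

### Step 2. Geometry of the cones

On $\Gamma_1$ we have $x_1\le\operatorname{Re}Z_1\le-|\cos\theta||Z_1|$. Therefore

$$|Z_2|\ge b|x_1|\ge q|Z_1|,\qquad|x_2|\le\frac{|Z_1|}b\le\frac{|Z_2|}{bq}.\tag{6.2}$$

The function $|Z_1|+|Z_2|$ is comparable to $|X|$. Hence $|Z_2|$ is comparable to $|X|$ on $\Gamma_1$.

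Let $\omega=\arcsin(1/(bq))$. The inequalities

$$\frac1{bq}<\frac qb=|\cos\theta|,\qquad\frac1{bq}<q^{-\gamma}<\cos(\gamma\theta)$$

give $\omega<\theta-\pi/2$ and $\omega<\pi/2-\gamma\theta$. Consequently

$$\frac\pi2+\omega<\theta,\qquad(1+\gamma)\Big(\frac\pi2+\omega\Big)<\pi .\tag{6.3}$$

We have $\operatorname{Re}Z_2\ge x_2$, with equality when $y\le0$. So (6.2) implies, on $\Gamma_1\setminus\{0\}$,

$$|\arg Z_2|\le\frac\pi2+\omega,\qquad\text{and}\qquad|\arg Z_2|\ge\frac\pi2-\omega\ \text{ if }y\le0 .\tag{6.4}$$

### Step 3. The gradient of $u_2$ dominates on $\Gamma_1$

By (6.1) and (6.2),

$$|\partial^\alpha u_1|+|\partial^\alpha f_1|\le C_\alpha\exp\big(-(1+\delta)|Z_2|^{-\gamma}\big)\quad\text{on }\Gamma_1 .\tag{6.5}$$

By (6.3) and (6.4), the cutoff in $u_2$ equals $1$ in a neighbourhood of $\Gamma_1\setminus\{0\}$. There, with $c_2=\kappa a_+/a_-$,

$$u_2=\operatorname{Re}\big(\Phi(Z_2)-c_2y_-\Phi'(Z_2)\big).$$

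Differentiating in $x_1$ and $x_2$, and using $b\ge1$, we obtain

$$|\nabla u_2|\ge|\Phi'(Z_2)|\,\Big|1-c_2y_-\frac{\Phi''(Z_2)}{\Phi'(Z_2)}\Big| .\tag{6.6}$$

Here

$$\Phi'=\gamma\zeta^{-1-\gamma}\Phi,\qquad\frac{\Phi''}{\Phi'}=\gamma\zeta^{-1-\gamma}\Big(1-\frac{1+\gamma}\gamma\zeta^\gamma\Big).$$

For $y\ge0$, the last factor in (6.6) equals $1$. For $y\le0$, (6.3) and (6.4) show that $(1+\gamma)|\arg Z_2|$ stays in a compact subinterval of $(0,\pi)$. Hence $|\sin\arg(\Phi''/\Phi')(Z_2)|\ge c>0$ for small $|X|$. Since $|1-tz|\ge|\sin\arg z|$ for every real $t$, the last factor in (6.6) is bounded below in this case too.

Combine this with (6.5) and $|\Phi(Z_2)|\ge\exp(-|Z_2|^{-\gamma})$. On $\Gamma_1\setminus\{0\}$, in a small ball, we get

$$|\nabla u|\ge c|\Phi(Z_2)|\ge c\exp(-|Z_2|^{-\gamma}).\tag{6.7}$$

In particular, $u$ is nontrivial.

On the same set, every derivative of $u_2$ is bounded by a power of $|X|^{-1}$ times $|\Phi(Z_2)|$. Together with (6.5) and (6.7), this gives

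$$|\partial^\alpha\nabla u|\le C_\alpha|X|^{-N_\alpha}|\nabla u| .\tag{6.8}$$

### Step 4. Correcting the coefficients

Define

$$F_1(X)=X\int_0^1t^2f_1(tX)\,dt .$$

This vector field is piecewise smooth and supported in $\Gamma_1$. On each side,

$$\operatorname{div}F_1=\int_0^1\frac d{dt}\big(t^3f_1(tX)\big)dt=f_1 .$$

Its normal component vanishes on $y=0$, so $\operatorname{div}F_1=f_1$ also holds in distributions across the interface. Since $|Z_2(tX)|=t|Z_2(X)|$, (6.5) gives

$$|\partial^\alpha F_1|\le C_\alpha\exp\big(-(1+\delta)|Z_2|^{-\gamma}\big)\quad\text{on }\Gamma_1 .\tag{6.9}$$

On $\Gamma_1\setminus\{0\}$ put

$$E_1=\frac{(F_1\cdot\nabla u)\,\nabla u\otimes\nabla u}{|\nabla u|^4}-\frac{F_1\otimes\nabla u+\nabla u\otimes F_1}{|\nabla u|^2},$$

and put $E_1=0$ elsewhere. This matrix is real and symmetric, and $E_1\nabla u=-F_1$.

By (6.7), $\nabla u\ne0$ in a neighbourhood of $\Gamma_1\setminus\{0\}$. The displayed formula remains valid in that neighbourhood, because $F_1=0$ outside $\Gamma_1$. So $E_1$ is piecewise smooth away from $0$.

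The formula is linear in $F_1$ and homogeneous of degree $-1$ in $\nabla u$. Therefore (6.7), (6.8) and (6.9) imply

$$|\partial^\alpha E_1|\le C_\alpha|X|^{-N_\alpha}\exp(-\delta|Z_2|^{-\gamma})\quad\text{on }\Gamma_1\setminus\{0\},$$

with new constants $C_\alpha,N_\alpha$. As $|Z_2|\le C|X|$, the matrix $E_1$ is piecewise smooth up to $0$ and vanishes there to infinite order.

Define $F_2$ and $E_2$ symmetrically, and set

$$A=A^0+E_1+E_2 .$$

On a small ball, $A$ is uniformly positive definite and

$$\operatorname{div}(A\nabla u)=f_1+f_2-\operatorname{div}F_1-\operatorname{div}F_2=0 .$$

This proves Theorem B. ∎

**Remark.** The same $u$ solves $L^0u=\mathbf b\cdot\nabla u$, where $\mathbf b=(f_1+f_2)\nabla u/|\nabla u|^2$ on $(\Gamma_1\cup\Gamma_2)\setminus\{0\}$ and $\mathbf b=0$ elsewhere. By (6.5), (6.7) and (6.8), $\mathbf b$ is piecewise smooth and vanishes to infinite order at $0$. Thus SUCP for (1.1) already fails for every piecewise *constant* matrix with a flat interface and $K>1$.

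## 7. Proof of Corollary D

Pulling back Theorem B by a flattening map gives a counterexample at any $C^{1,1}$ interface, with piecewise Lipschitz coefficients and any prescribed values $A_\pm(X_0)$ for which $K>1$. Together with Theorems A and C, this proves the equivalence and the last two inequalities in (1.3).

For the first inequality, let $K>1$ and $\gamma=\frac1{30}\min\{1,K-1\}$. Then $\pi\gamma<1$ and

$$\log K\ge(\log2)\min\{1,K-1\}>2\pi^2\gamma .$$

Since $-\log\cos t\le t^2$ on $[0,1]$, it follows that $K^{\gamma/2}\cos(\pi\gamma)>1$. So (1.2) holds for $\theta$ close to $\pi$.

Finally, fix $\gamma\in(0,1)$ and choose $\theta\in(\pi/2,\pi)$ with $\gamma\theta<\pi/2$. Then (1.2) holds for all large $K$. Hence $\gamma_-(K)\to1$. ∎

## References

1. G. Alessandrini, R. Magnanini, Elliptic equations in divergence form, geometric critical points of solutions, and Stekloff eigenfunctions, *SIAM J. Math. Anal.* 25 (1994).
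2. S. Alinhac, Non-unicité pour des opérateurs différentiels à caractéristiques complexes simples, *Ann. Sci. École Norm. Sup.* 13 (1980).
3. N. Aronszajn, A. Krzywicki, J. Szarski, A unique continuation theorem for exterior differential forms on Riemannian manifolds, *Ark. Mat.* 4 (1962).
4. M. Bellassoued, J. Le Rousseau, Carleman estimates for elliptic operators with complex coefficients. Part II: transmission problems, arXiv:1605.02535.
5. C. I. Cârstea, J.-N. Wang, Propagation of smallness for an elliptic PDE with piecewise Lipschitz coefficients, *J. Differential Equations* 268 (2020).
6. T. Dai, E. Francini, S. Vessella, Doubling inequality and strong unique continuation for an elliptic transmission problem, arXiv:2505.23423.
7. M. Di Cristo, E. Francini, C.-L. Lin, S. Vessella, J.-N. Wang, Carleman estimate for second order elliptic equations with Lipschitz leading coefficients and jumps at an interface, *J. Math. Pures Appl.* 108 (2017); arXiv:1505.06084.
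8. E. Francini, C.-L. Lin, S. Vessella, J.-N. Wang, Three-region inequalities for the second order elliptic equation with discontinuous coefficients and size estimate, *J. Differential Equations* 261 (2016).
9. E. Francini, S. Vessella, J.-N. Wang, Carleman estimate for complex second order elliptic operators with discontinuous Lipschitz coefficients, *J. Spectr. Theory* 12 (2022), 535–571.
10. L. Hörmander, *Linear Partial Differential Operators*, Springer, 1963, Chapter VIII.
11. L. Hörmander, Uniqueness theorems for second order elliptic differential equations, *Comm. Partial Differential Equations* 8 (1983).
12. N. Lerner, *Carleman Inequalities: An Introduction and More*, Springer, 2019.
13. J. Le Rousseau, N. Lerner, Carleman estimates for anisotropic elliptic operators with jumps at an interface, *Anal. PDE* 6 (2013), 1601–1648.
14. J. Le Rousseau, L. Robbiano, Carleman estimate for elliptic operators with coefficients with jumps at an interface in arbitrary dimension and application to the null controllability of linear parabolic equations, *Arch. Ration. Mech. Anal.* 195 (2010).
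15. L. Li, V. Šverák, Backward uniqueness for the heat equation in cones, *Comm. Partial Differential Equations* 37 (2012).
16. R. Regbaoui, Strong uniqueness for second order differential operators, *J. Differential Equations* 141 (1997).
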